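\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[the mean multiplicity of zeta zeros]{the mean multiplicity of the zeros of the riemann zeta-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show unconditionally that the squares of the multiplicities of the zeros of the Riemann zeta-function up to a large height $T$ add up to at most $1.3322N(T)$. This removes the Riemann Hypothesis from Montgomery's bound $(4/3+o(1))N(T)$.
\end{abstract}
\maketitle

\section{Introduction}
Write $s=\sigma+it$, let $\rho=\beta+i\gamma$ denote a non-trivial zero of the Riemann zeta-function $\zeta(s)$, and let $m_\rho$ be its multiplicity. Every sum over zeros below runs over \emph{distinct} zeros. Put
\begin{align}
   N(T)=\sum_{0<\gamma\le T}m_\rho,\qquad N^*(T)=\sum_{0<\gamma\le T}m_\rho^2.\notag
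\end{align}
The first sum is given by the classical formula (see \cite{Tit})
\begin{align}
\label{RvM}
   N(T)=\frac{T}{2\pi}\log\frac{T}{2\pi e}+S(T)+O(1),
\end{align}
where $S(T)=\pi^{-1}\arg\zeta(1/2+iT)\ll\log T$. The ratio $N^*(T)/N(T)$ is the mean multiplicity of the first $N(T)$ zeros. All zeros are conjectured to be simple, in which case this ratio is $1$.

In 1973, Montgomery \cite{Mon-Pair} proved on the Riemann Hypothesis (RH) that
\begin{align}
\label{Mont}
   N^*(T)\le\Big(\frac43+o(1)\Big)N(T),
\end{align}
and deduced that at least two thirds of the zeros are simple. Still on RH, Montgomery and Taylor \cite{Mon-Dist} replaced $4/3$ by
\begin{align}
   C_0=\frac12+\frac1{\sqrt2}\cot\frac1{\sqrt2}=1.327499\ldots,\notag
\end{align}
and Chirre, Gon\c calves and de Laat \cite{CGL} replaced it by $1.3208$.

The pair correlation formula behind (\ref{Mont}) was made unconditional by Aryan \cite{Ary} and by Baluyot, Goldston, Suriajaya and Turnage-Butterbaugh \cite{BGST-Unc}. Without RH, however, its terms need not be non-negative, so the off-diagonal terms cannot be discarded. In \cite{BGST-Pair, GS} this difficulty is met by assuming that all zeros lie within a small multiple of $1/\log T$ of the critical line. In 2026, an argument found by Claude and verified by Alp\"oge and Furman \cite{AF} showed with no hypothesis that more than two thirds of the zeros are simple and on the critical line. Lamzouri \cite{Lam} gave another proof, and refinements appear in \cite{CZ, Kna}.

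These papers recover Montgomery's corollary on simple zeros, but not the inequality (\ref{Mont}). The weight that they attach to a zero grows only linearly with its multiplicity, whereas (\ref{Mont}) requires a quadratic weight. It is known unconditionally that $N^*(T)\ll N(T)$, by the work of Fujii \cite{Fuj}. The explicit forms of his method, due to Korolev \cite{Kor} and to Simoni\v c, Trudgian and Turnage-Butterbaugh \cite{STT}, lead to very large constants.

We prove that (\ref{Mont}) holds unconditionally.
\begin{theorem}
\label{thm1}
The inequality
\begin{align}
   N^*(T)\le1.3322N(T)\notag
\end{align}
holds for all large $T$.
\end{theorem}

We note that $N^*(T)$ counts the pairs of zeros with $\rho=\rho'$. The number of pairs with $\gamma=\gamma'$, studied in \cite{BGST-Pair, GS}, is the same on RH but may be larger otherwise, and Theorem \ref{thm1} does not bound it.

The proof needs a strong estimate for the zeros of high multiplicity. With $x_+=\max(x,0)$, let
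\begin{align}
   E_k(T)=\sum_{0<\gamma\le T}(m_\rho-k)_+,\qquad \kappa_k=\limsup_{T\to\infty}\frac{E_k(T)}{N(T)}.\notag
\end{align}
\begin{theorem}
\label{thm2}
For every integer $k\ge1$ we have $\kappa_k\le30k\,(16.3)^{-k}$. Moreover,
\begin{align}
\label{num}
   \kappa_3<0.00889,\qquad \kappa_4<0.000726,\qquad \sum_{k\ge5}\kappa_k<0.000113.
\end{align}
\end{theorem}

Since $m\le(k+1)(m-k)$ for $m\ge k+1$, it follows that more than 96.4\% of the zeros, counted with multiplicity, have multiplicity at most three, and more than 99.6\% have multiplicity at most four. For comparison, Theorem 4 of \cite{STT} bounds the proportion of zeros of multiplicity $k$ by $1.014\exp(-6.459\cdot10^{-7}k)$. That bound is uniform in $k$, while ours is for fixed $k$.

From now on $T$ is large and $L$ stands for $\log T$. We split $m_\rho^2$ at the level $\tau=2+\sqrt2$. Define
\begin{align}
   \phi(x)=x^2-(x-\tau)_+^2,\qquad \Phi(T)=\sum_{0<\gamma\le T}\phi(m_\rho).\notag
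\end{align}
The function $\phi$ is convex. It equals $x^2$ for $x\le\tau$ and $2\tau x-\tau^2$ for $x\ge\tau$. For every integer $m\ge1$,
\begin{align}
   (m-\tau)_+^2=(6-4\sqrt2)(m-3)_++(2\sqrt2-1)(m-4)_++2\sum_{k\ge5}(m-k)_+,\notag
\end{align}
because both sides vanish for $m\le3$ and they have the same second differences. Summing over the zeros gives
\begin{align}
\label{split}
   N^*(T)=\Phi(T)+(6-4\sqrt2)E_3(T)+(2\sqrt2-1)E_4(T)+2\sum_{k\ge5}E_k(T).
\end{align}

To estimate $E_k(T)$ we use a function of the form
\begin{align}
\label{Gform}
   G(s)=\zeta(s)\psi_0(s)+\zeta'(s)\psi_1(s)+\cdots+\zeta^{(k)}(s)\psi_k(s).
\end{align}
Whatever the entire functions $\psi_j$ are, $G$ vanishes at $\rho$ to order at least $m_\rho-k$. The case $k=1$, with two independent mollifiers, was used by Wu \cite{Wu} to count distinct zeros; see Farmer \cite{Far} and Ki and Lee \cite{KL} for other ways of detecting multiple zeros with derivatives. In section \ref{sec2} we construct all $k+1$ mollifiers from the reproducing kernel of the Legendre polynomials and prove Theorem \ref{thm2}. In section \ref{sec3} we show that $\Phi(T)\le(C_0+o(1))N(T)$, using the method of \cite{AF, Lam} and a matrix inequality from \cite{CZ}. The two estimates are inserted into (\ref{split}) in section \ref{sec4}.

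\section{upper bound for $E_k(T)$}
\label{sec2}
Fix $k\ge1$, $0<\theta<4/7$ and $R>0$, and put $y=T^\theta$ and $\sigma_0=1/2-R/L$. For a real polynomial $P$ with $P(0)=0$, let
\begin{align}
   M(s,P)=\sum_{n\le y}\frac{\mu(n)}{n^s}P\Big(\frac{\log y/n}{\log y}\Big).\notag
\end{align}
Fix real polynomials $P_0,\dots,P_k$ such that
\begin{align}
\label{bdry}
   P_0(0)=\cdots=P_k(0)=0,\qquad P_0(1)=1.
\end{align}
Implied constants in this section may depend on all these choices. In (\ref{Gform}) we take
\begin{align}
   G(s)=\sum_{j=0}^k\Big(-\frac1L\Big)^j\zeta^{(j)}(s)\,M(s+R/L,P_j).\notag
\end{align}

For $\sigma>1$ we have $G(s)=1+\sum_{n\ge2}g_nn^{-s}$, where $g_n\ll d(n)(1+\log n)^k$ uniformly in $T$. So there is a constant $\sigma_1\ge2$, independent of $T$, such that
\begin{align}
   |G(s)-1|\le2^{\sigma_1-\sigma-1}\qquad(\sigma\ge\sigma_1).\notag
\end{align}
In this half-plane $\log G(s)$ is analytic and $O(2^{-\sigma})$. Moving the path of integration to the right, we find
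\begin{align}
   \int_T^{2T}\log|G(\sigma_1+it)|\,dt\ll1.\notag
\end{align}
Also $\text{Re}\,G(\sigma_1+it)\ge1/2$, and $G(s)\ll T^{O(1)}$ for $\sigma\ge0$ and $T/2\le t\le3T$. By Jensen's theorem, as in \S9.4 of \cite{Tit}, it follows that $\arg G(s)\ll L$ on the horizontal sides of the rectangle $\sigma_0\le\sigma\le\sigma_1$, $T\le t\le2T$. If such a side contains a zero of $G$, we take the limit from above. Littlewood's lemma (\S9.9 of \cite{Tit}) now gives
\begin{align}
\label{Litt}
   2\pi\sum_{T<\operatorname{Im}z\le2T}\nu_z\,(\operatorname{Re}z-\sigma_0)_+=\int_T^{2T}\log|G(\sigma_0+it)|\,dt+O(L),
\end{align}
where $z$ runs over the zeros of $G$ and $\nu_z$ is the order of $z$.

A zero $\rho$ of $\zeta(s)$ with $m_\rho>k$ is a zero of $G$ with $\nu_\rho\ge m_\rho-k$. The zeros $\rho$ and $1-\bar\rho$ have the same ordinate and the same multiplicity, and
\begin{align}
   \frac12\Big((\beta-\sigma_0)_++(1-\beta-\sigma_0)_+\Big)\ge\frac12-\sigma_0=\frac RL.\notag
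\end{align}
Hence the left side of (\ref{Litt}) is at least $2\pi RL^{-1}(E_k(2T)-E_k(T))$, wherever the zeros lie. Since the logarithm is concave, we obtain
\begin{align}
\label{count}
   E_k(2T)-E_k(T)\le\frac{TL}{4\pi R}\log\Big(\frac1T\int_T^{2T}|G(\sigma_0+it)|^2dt\Big)+O(L^2).
\end{align}

The mean square on the right is supplied by the following result of Conrey.
\begin{lemma}
\label{lem1}
Let $0<\theta<4/7$, and let $\Delta=T^{1-\delta}$ with $\delta>0$ fixed and sufficiently small. Let $P,Q$ be real polynomials with $P(0)=Q(0)=0$, and put
\begin{align}
   F(t)=\zeta\Big(\frac12+\frac aL+it\Big)\zeta\Big(\frac12+\frac bL-it\Big)M\Big(\frac12+it,P\Big)M\Big(\frac12-it,Q\Big).\notag
\end{align}
Then, uniformly for bounded $a,b\in\mathbb C$ and $T\le w\le2T$,
\begin{align}
   &\frac1{\Delta\sqrt\pi}\int_{-\infty}^\infty e^{-(t-w)^2/\Delta^2}F(t)\,dt=P(1)Q(1)\notag\\
   &\qquad+\frac1\theta\int_0^1\!\!\int_0^1e^{-(a+b)x}\big(P'(u)-a\theta P(u)\big)\big(Q'(u)-b\theta Q(u)\big)\,dx\,du+o(1).\notag
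\end{align}
\end{lemma}
This is proved in \cite{Con}. It is also stated in section 2 of \cite{Wu}, where the main term is written as
\begin{align}
   \frac{\Sigma(b,a)-e^{-a-b}\Sigma(-a,-b)}{\theta(a+b)},\qquad \Sigma(a,b)=\int_0^1(P'+a\theta P)(Q'+b\theta Q)\,du.\notag
\end{align}
The two forms agree because $\Sigma(b,a)-\Sigma(-a,-b)=\theta(a+b)P(1)Q(1)$.

By the definition of $G$,
\begin{align}
   G(\sigma_0+it)=\sum_{j=0}^k(-\partial_a)^j\zeta\Big(\frac12+\frac aL+it\Big)M\Big(\frac12+it,P_j\Big)\bigg|_{a=-R},\notag
\end{align}
and the complex conjugate of $G(\sigma_0+it)$ is $G(\sigma_0-it)$. The integral and the main term in Lemma \ref{lem1} are analytic in $a$ and $b$, and the error is uniform. So Cauchy's formula allows us to differentiate in $a$ and $b$. We have
\begin{align}
   (-\partial_a)^j\Big(e^{-ax}\big(P'(u)-a\theta P(u)\big)\Big)=(\partial_u+\theta\partial_x)\big(x^je^{-ax}P(u)\big),\notag
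\end{align}
and the term $P(1)Q(1)$ survives only when no derivative is taken. Therefore, uniformly for $T\le w\le2T$,
\begin{align}
\label{smooth}
   \frac1{\Delta\sqrt\pi}\int_{-\infty}^\infty e^{-(t-w)^2/\Delta^2}|G(\sigma_0+it)|^2dt=1+J(A)+o(1),
\end{align}
where $A(x,u)=\sum_{j=0}^kx^jP_j(u)$ and
\begin{align}
   J(A)=\frac1\theta\int_0^1\!\!\int_0^1\Big((\partial_u+\theta\partial_x)\big(e^{Rx}A(x,u)\big)\Big)^2dx\,du.\notag
\end{align}

Integrate (\ref{smooth}) over $T\le w\le2T$. The resulting weight in $t$ is non-negative, and it is $1+o(1)$ uniformly on $[T+\Delta L,2T-\Delta L]$. The rest of $[T,2T]$ is covered by $O(L)$ intervals $[w-\Delta,w+\Delta]$ with $T\le w\le2T$. On each of them the integral of $|G(\sigma_0+it)|^2$ is $O(\Delta)$, by (\ref{smooth}). Thus
\begin{align}
   \frac1T\int_T^{2T}|G(\sigma_0+it)|^2dt\le1+J(A)+o(1).\notag
\end{align}
We put this into (\ref{count}), use $N(2T)-N(T)\sim TL/(2\pi)$, and sum over dyadic intervals. This yields
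\begin{align}
\label{kJ}
   \kappa_k\le\frac{\log(1+J(A))}{2R}\le\frac{J(A)}{2R}.
\end{align}
The inequality (\ref{kJ}) remains valid for any real functions $P_j\in C^1[0,1]$ satisfying (\ref{bdry}). Indeed, such functions are $C^1$-limits of polynomials satisfying (\ref{bdry}), and $J$ is continuous in the $C^1$ norm.

We now choose $A$. Let $\ell_j$ be the Legendre polynomial of degree $j$, with $\ell_j(1)=1$, and let
\begin{align}
   B_k(x,x')=\sum_{j=0}^k(2j+1)\ell_j(1-2x)\ell_j(1-2x').\notag
\end{align}
By orthogonality, for every real $x'$,
\begin{align}
\label{repro}
   \int_0^1B_k(x,x')^2dx=B_k(x',x').
\end{align}
Put $I_k(\theta)=\int_0^\theta B_k(-v,-v)\,dv$ and
\begin{align}
   A(x,u)=\frac{\theta\,e^{R\theta(1-u)}}{I_k(\theta)}\int_0^uB_k\big(x-\theta(u-r),-\theta(1-r)\big)\,dr.\notag
\end{align}
This is a polynomial in $x$ of degree at most $k$, whose coefficients are smooth in $u$. It satisfies $A(x,0)=0$ and $A(0,1)=1$, so (\ref{bdry}) holds. The operator $\partial_u+\theta\partial_x$ annihilates every function of $x-\theta u$. When it is applied to $e^{Rx}A(x,u)$, only the upper limit of integration contributes, and
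\begin{align}
   (\partial_u+\theta\partial_x)\big(e^{Rx}A(x,u)\big)=\frac{\theta}{I_k(\theta)}e^{R(x+\theta(1-u))}B_k\big(x,-\theta(1-u)\big).\notag
\end{align}
Substituting $v=\theta(1-u)$ and using (\ref{repro}), we get
\begin{align}
   J(A)=\frac1{I_k(\theta)^2}\int_0^\theta\!\!\int_0^1e^{2R(x+v)}B_k(x,-v)^2dx\,dv\le\frac{e^{2R(1+\theta)}}{I_k(\theta)}.\notag
\end{align}
Take $R=1/(2+2\theta)$ in (\ref{kJ}) and let $\theta\to4/7$. Writing $I_k=I_k(4/7)$, we arrive at
\begin{align}
\label{main}
   \kappa_k\le\frac{11e}{7I_k},\qquad I_k=\sum_{j=0}^kh_j,\qquad h_j=\frac{2j+1}2\int_1^{15/7}\ell_j(z)^2dz.
\end{align}

It remains to bound $I_k$ from below. The relations $z\ell_j'-\ell_{j-1}'=j\ell_j$ and $\ell_j'-z\ell_{j-1}'=j\ell_{j-1}$ give
\begin{align}
   \frac d{dz}\Big(z(\ell_j^2+\ell_{j-1}^2)-2\ell_j\ell_{j-1}\Big)=(2j+1)\ell_j^2-(2j-1)\ell_{j-1}^2.\notag
\end{align}
Let $\lambda_j=\ell_j(15/7)$. Then $h_0=4/7$ and, for $j\ge1$,
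\begin{align}
\label{rec}
   h_j-h_{j-1}=\frac47(\lambda_j^2+\lambda_{j-1}^2)+\frac12(\lambda_j-\lambda_{j-1})^2.
\end{align}
In particular,
\begin{align}
\label{low}
   I_k\ge h_k\ge\frac47\lambda_k^2.
\end{align}
We have $15/7=(\omega+\omega^{-1})/2$ with $\omega=(15+4\sqrt{11})/7$, and $\omega^2>16.3$. The generating function of the Legendre polynomials gives
\begin{align}
   \lambda_k=4^{-k}\sum_{j=0}^k\binom{2j}j\binom{2k-2j}{k-j}\omega^{k-2j}\ge4^{-k}\binom{2k}k\omega^k\ge\frac{\omega^k}{2\sqrt k}.\notag
\end{align}
Together with (\ref{main}) and (\ref{low}), this shows that $\kappa_k\le11ek\,\omega^{-2k}$. As $11e<30$, the first assertion of Theorem \ref{thm2} follows.

For the numerical bounds we use the three-term recurrence
\begin{align}
\label{three}
   \lambda_{j+1}=\frac{15}7\lambda_j+\frac j{j+1}\Big(\frac{15}7\lambda_j-\lambda_{j-1}\Big).
\end{align}
It gives
\begin{align}
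   (\lambda_0,\dots,\lambda_5)=\Big(1,\ \frac{15}7,\ \frac{313}{49},\ \frac{7335}{343},\ \frac{25863}{343},\ \frac{657225}{2401}\Big),\notag
\end{align}
and then (\ref{rec}) gives
\begin{align}
   h_0>0.57,\quad h_1>4.41,\quad h_2>39.36,\quad h_3>436.46,\quad h_4>5405.5.\notag
\end{align}
So $I_3>480.8$ and $I_4>5886$. Since $11e/7<4.2716$, the bounds for $\kappa_3$ and $\kappa_4$ in (\ref{num}) follow from (\ref{main}). By (\ref{three}) and induction the sequence $\lambda_j$ is increasing, and hence
\begin{align}
   \lambda_{j+1}\ge\Big(\frac{15}7+\frac56\cdot\frac87\Big)\lambda_j>3\lambda_j\qquad(j\ge5).\notag
\end{align}
As $\lambda_5>273$, we conclude from (\ref{main}) and (\ref{low}) that
\begin{align}
   \sum_{k\ge5}\kappa_k\le4.2716\cdot\frac74\cdot\frac98\cdot\frac1{273^2}<0.000113.\notag
\end{align}
This proves Theorem \ref{thm2}.

\section{upper bound for $\Phi(T)$}
\label{sec3}
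Alp\"oge and Furman \cite{AF} and Lamzouri \cite{Lam} read a pair correlation sum as the squared Hilbert--Schmidt norm of a Hermitian form. A pair of zeros off the critical line contributes at most one positive direction to this form. In \cite{AF, CZ, Lam} the multiple zeros on the line are grouped with those pairs. Here we keep them in the semidefinite part of the form, where convexity retains the weight $\phi(m_\rho)$. We need two known lemmas.

\begin{lemma}
\label{lem3}
For each $\epsilon>0$ there is a real even function $\eta\in C_c^\infty((-1/2,1/2))$ with $\int\eta^2=1$ such that the kernel $K(z)=\int\eta(u)^2e^{-2\pi iuz}du$ satisfies
\begin{align}
   \sum_{0<\gamma,\gamma'\le T}m_\rho m_{\rho'}K\Big(i(\rho-\rho')\frac L{2\pi}\Big)^2=(C_\eta+o(1))N(T),\notag
\end{align}
where $|C_\eta-C_0|<\epsilon$.
\end{lemma}
This is Lemma 3.2 of Lamzouri \cite{Lam}. It is unconditional, and is derived there from Lemma 5 of \cite{BGST-Unc}.

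\begin{lemma}
\label{lem4}
Let $Y$ and $Z$ be self-adjoint operators on a finite-dimensional Hilbert space. Suppose that $Y$ is positive semidefinite and that $Z$ has at most $n$ positive eigenvalues, counted with multiplicity. Then
\begin{align}
   \tr\big((Y+Z)^2\big)\ge\tr\phi(Y)+2\tau\tr Z-\tau^2n.\notag
\end{align}
\end{lemma}
This is Lemma 4.1 of Cobeli and Zaharescu \cite{CZ}, a form of the rank--trace inequality of \cite{AF}. We recall their argument.
\begin{proof}
Let $Z=Z_+-Z_-$ be the decomposition into positive and negative parts. We have $Z_-Z_+=0$ and $\tr(YZ_+)\ge0$. Also, each of the at most $n$ non-zero eigenvalues $x$ of $Z_+$ satisfies $x^2\ge2\tau x-\tau^2$. Hence
\begin{align}
   \tr\big((Y+Z)^2\big)&\ge\tr\big((Y-Z_-)^2\big)+\tr(Z_+^2)\notag\\
   &\ge\tr\big((Y-Z_-)^2\big)+2\tau\tr Z_-+2\tau\tr Z-\tau^2n.\notag
\end{align}
Take an orthonormal basis of eigenvectors of $Y$, with eigenvalues $p_j$, and let $q_j\ge0$ be the diagonal entries of $Z_-$ in this basis. Then
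\begin{align}
   \tr\big((Y-Z_-)^2\big)+2\tau\tr Z_-\ge\sum_j\big((p_j-q_j)^2+2\tau q_j\big)\ge\sum_j\phi(p_j),\notag
\end{align}
since the minimum of $(p-q)^2+2\tau q$ over $q\ge0$ is $\phi(p)$, attained at $q=(p-\tau)_+$.
\end{proof}

Fix $\epsilon>0$ and take $\eta$ from Lemma \ref{lem3}. In the rest of this section all zeros have $0<\gamma\le T$. Write $\rho^*=1-\bar\rho$, and define $f_\rho\in L^2(\mathbb R)$ by
\begin{align}
   f_\rho(u)=\eta(u)T^{(\rho-1/2)u}.\notag
\end{align}
With the inner product linear in its first argument,
\begin{align}
\label{inner}
   \langle f_\rho,f_{\rho'^*}\rangle=\int\eta(u)^2T^{(\rho-\rho')u}du=K\Big(i(\rho-\rho')\frac L{2\pi}\Big).
\end{align}
On the span of the $f_\rho$ define
\begin{align}
   Yv=\sum_{\beta=1/2}m_\rho\langle v,f_\rho\rangle f_\rho,\qquad Zv=\sum_{\beta\ne1/2}m_\rho\langle v,f_{\rho^*}\rangle f_\rho.\notag
\end{align}
The operator $Y$ is positive semidefinite, and $Z$ is self-adjoint because $m_{\rho^*}=m_\rho$. We have $\rho^*=\rho$ when $\beta=1/2$, the kernel $K$ is even, and $K(0)=1$. So (\ref{inner}) gives
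\begin{align}
\label{traces}
   \tr\big((Y+Z)^2\big)=\sum_{\rho,\rho'}m_\rho m_{\rho'}K\Big(i(\rho-\rho')\frac L{2\pi}\Big)^2,\qquad \tr Z=2\sum_{\beta>1/2}m_\rho.
\end{align}

Let $n$ be the number of distinct zeros with $\beta>1/2$. If $v$ is orthogonal to the $n$ corresponding vectors $f_\rho$, then every term of
\begin{align}
   \langle Zv,v\rangle=\sum_{\beta\ne1/2}m_\rho\langle v,f_{\rho^*}\rangle\langle f_\rho,v\rangle\notag
\end{align}
vanishes. Any subspace of dimension $n+1$ contains such a vector $v\ne0$. Thus $Z$ has at most $n$ positive eigenvalues, and Lemma \ref{lem4} shows that
\begin{align}
\label{two}
   \tr\big((Y+Z)^2\big)\ge\tr\phi(Y)+\sum_{\beta>1/2}(4\tau m_\rho-\tau^2).
\end{align}

Consider first the zeros on the critical line. Let $\Gamma$ be the Gram matrix of the vectors $\sqrt{m_\rho}f_\rho$ with $\beta=1/2$. It has the same non-zero eigenvalues as $Y$, and $\phi(0)=0$, so $\tr\phi(Y)=\tr\phi(\Gamma)$. The diagonal entries of $\Gamma$ are the numbers $m_\rho$. If $\Gamma$ has eigenvalues $p_j$ and is diagonalized by the unitary matrix $U$, then $m_\rho=\sum_j|U_{\rho j}|^2p_j$. By the convexity of $\phi$,
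\begin{align}
\label{on}
   \sum_{\beta=1/2}\phi(m_\rho)\le\sum_{\beta=1/2}\sum_j|U_{\rho j}|^2\phi(p_j)=\tr\phi(Y).
\end{align}

For the zeros off the line we use
\begin{align}
\label{off}
   4\tau m-\tau^2\ge2\phi(m)\qquad(m\ge1).
\end{align}
If $m\ge\tau$, the left side exceeds the right side by $\tau^2$. If $1\le m\le\tau$, the difference is
\begin{align}
   \tau^2-2(\tau-m)^2\ge\tau^2-2(\tau-1)^2=0.\notag
\end{align}
This is the reason for the choice $\tau=2+\sqrt2$, a value that also occurs in \cite{Lam}. By (\ref{off}), the last sum in (\ref{two}) is at least $\sum_{\beta\ne1/2}\phi(m_\rho)$.

It now follows from (\ref{two}) and (\ref{on}) that $\Phi(T)\le\tr((Y+Z)^2)$. We apply (\ref{traces}) and Lemma \ref{lem3}, and then let $\epsilon\to0$, to obtain
\begin{align}
\label{Phi}
   \limsup_{T\to\infty}\frac{\Phi(T)}{N(T)}\le C_0<1.3275.
\end{align}

\section{completion of the proof}
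\label{sec4}
Theorem \ref{thm2} concerns each fixed $k$, so we must first truncate the series in (\ref{split}). We use the unconditional estimate
\begin{align}
   \int_T^{2T}|S(t+1/L)-S(t)|^4dt\ll T,\notag
\end{align}
which goes back to Fujii \cite{Fuj} and is a special case of Theorem 4 of Tsang \cite{Tsa}. By (\ref{RvM}) it implies
\begin{align}
   \frac1L\sum_{T+1/L<\gamma\le2T}m_\rho^4\le\int_T^{2T}\big(N(t+1/L)-N(t)\big)^4dt\ll T.\notag
\end{align}
The zeros with $T<\gamma\le T+1/L$ have total multiplicity $O(L)$, so they add $O(L^4)$ to the sum of $m_\rho^4$. Summing over dyadic intervals, we get $\sum_{0<\gamma\le T}m_\rho^4\ll N(T)$. Hence, for every integer $k_0\ge5$,
\begin{align}
   2\sum_{k>k_0}E_k(T)\le\sum_{\substack{0<\gamma\le T\\ m_\rho>k_0}}m_\rho^2\ll\frac{N(T)}{k_0^2},\notag
\end{align}
with an absolute implied constant.

Divide (\ref{split}) by $N(T)$, let $T\to\infty$, and then let $k_0\to\infty$. By (\ref{Phi}) and (\ref{num}),
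\begin{align}
   \limsup_{T\to\infty}\frac{N^*(T)}{N(T)}&\le C_0+(6-4\sqrt2)\kappa_3+(2\sqrt2-1)\kappa_4+2\sum_{k\ge5}\kappa_k\notag\\
   &<1.3275+0.003052+0.001328+0.000226\notag\\
   &<1.3322.\notag
\end{align}
This establishes Theorem \ref{thm1}. Since $1.3322<4/3$, Montgomery's inequality (\ref{Mont}) holds without RH.

\end{document}
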